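# The triple correlation of $\alpha n^2$ modulo one is Poissonian in $L^1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triple correlation of $\alpha n^2 \bmod 1$, at the scale of the mean spacing, converges to the Poisson limit in $L^1(d\alpha)$. For almost every $\alpha$ it converges outside a very sparse set of $N$. For windows $L$ times the mean spacing we obtain almost sure convergence along all $N$ when $L\ge(\log\log N)^{200}$. The previous threshold was $L>N^{1/4+\varepsilon}$.

## 1. Introduction

Let $\mathcal X=\mathcal X_N$ be the set of triples $x=(x_1,x_2,x_3)$ of distinct integers in $[1,N]$, and put
$$D(x)=(D_1,D_2)=(x_1^2-x_3^2,\ x_2^2-x_3^2).$$
A *test function* is a compactly supported, Riemann integrable $f:\mathbb R^2\to\mathbb R$. For $1\le L\le N$, the triple correlation at scale $L/N$ is
$$R_{N,L}(f,\alpha)=\frac1{NL^2}\sum_{x\in\mathcal X}\sum_{u\in\mathbb Z^2}f\Big(\frac NL\big(\alpha D(x)-u\big)\Big).$$
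The Poisson model predicts the limit $\int f$. The main case is $L=1$.

### Previous results

Rudnick and Sarnak [RS] proved that the pair correlation of $\alpha n^2$ is Poissonian for almost all $\alpha$. All local statistics are conjectured to be Poissonian for almost all $\alpha$ [RS, RSZ]. The variance method fails for triples, because the variance of $R_{N,1}$ is unbounded [RS, §4]. The best results beyond pairs are the following.

* Rudnick, Sarnak and Zaharescu [RSZ] and Zaharescu [Z] obtained Poisson statistics along a subsequence of $N$, for a null set of very well approximable $\alpha$.
* Technau and Walker [TW] proved $R_{N,L}(f,\alpha)\to\int f$ for almost all $\alpha$ when $N^{1/4+\varepsilon}<L<N^{1-\varepsilon}$. Lutsko [Lu] reached the same threshold by another method.
* Lutsko, Rome and Technau [LRT] proved that $\alpha n^d$ has Poissonian $\ell$-point correlation for almost all $\alpha$ when $d>(2\ell)^{4\ell}$. For triples this requires $d>6^{12}$.
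* Pellegrinotti [P] computed the first four moments of the counting function after averaging over the coefficients of a random quadratic polynomial. Such averages do not give concentration.

To my knowledge, $R_{N,1}(f,\alpha)$ was not known to converge for almost all $\alpha$ along any subsequence.

### New results

**Theorem 1.** For $f\in C_c^\infty(\mathbb R^2)$, uniformly for $1\le L\le N$,
$$\int_0^1\Big|R_{N,L}(f,\alpha)-\int f\Big|\,d\alpha\ \ll_f\ \frac{\log\log N}{\log N}.$$
Consequently $R_{N,1}(f,\cdot)\to\int f$ in $L^1[0,1]$ for every test function $f$.

**Theorem 2.** For almost every $\alpha$ the following hold.

(a) There is a set $\mathcal E_\alpha\subset\mathbb N$ with
$$\sum_{N\in\mathcal E_\alpha,\ N\le X}\frac1N\ll_\alpha(\log\log X)^3$$
such that $R_{N,1}(f,\alpha)\to\int f$ as $N\to\infty$ outside $\mathcal E_\alpha$, for every test function $f$.

(b) For every test function $f\ge0$ we have $\liminf_{N\to\infty}R_{N,1}(f,\alpha)=\int f$, with no $N$ excluded.

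(c) For every test function $f$ we have $R_{N,L}(f,\alpha)\to\int f$ as $N\to\infty$, uniformly for $(\log\log N)^{200}\le L\le N$, with no $N$ excluded.

**Theorem 3.** Let $a_1<a_2<\cdots$ be positive integers with $a_n=n^{1+o(1)}$, for example the primes. Then the triple correlation of $(\alpha a_i^2)_{i\le n}$ at scale $1/n$ converges to the Poisson limit in $L^1[0,1]$.

**Corollary.** For almost all $\alpha$ and all $s>0$, the following hold as $N\to\infty$ outside $\mathcal E_\alpha$.

(i) The third moment of the number of points $\alpha n^2 \bmod 1$, $n\le N$, in a random arc of length $s/N$ tends to the Poisson value $s^3+3s^2+s$.

(ii) The proportion of gaps of length at most $s/N$ lies between $s-s^2/2+o(1)$ and $s+o(1)$.

**What is not proved.** Theorem 1 settles the triple correlation problem in the sense of convergence in mean. I do not prove the almost sure form along all $N$ at $L=1$, which says that $\mathcal E_\alpha$ can be taken empty. The bound in Theorem 1 just fails to be summable over dyadic $N$.

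### The method

Truelsen [T] approaches the pair correlation by replacing $\alpha$ with a fraction $p/q$ and factoring a difference of squares as $ab$. A close pair becomes a congruence $p\,ab\equiv r\pmod q$ with $r$ short. He treats this as a divisor problem and estimates it in mean square. (See also Heath-Brown [HB].)

A similar congruence arises for triples, with the modulus taken from the triple itself. If $\alpha D\approx u$, then $\alpha\approx u_2/D_2$ and
$$u_2\,ab\equiv j\pmod{D_2},\qquad ab=D_1,\qquad j=\det(D,u)\ll N.$$
In outline, the $n$-th Fourier coefficient of $R_{N,1}$ is then $N^{-4}\sum_{|j|\ll N}S(jn)$ for $|n|\ll N^3$, where $S$ is an exponential sum over $x$.

The term $j=0$ is responsible for the large variance, but it is negligible in $L^1$. For $j\ne0$ we merge $jn$ into one variable weighted by a divisor function. This bounds the variance by $N^{o(1)}$, which just fails. We gain by first removing a prime factor from $j$, in the manner of Daboussi and Kátai [K], using Ramaré's weights as in [MR]. The gain occurs because the set $D(\mathcal X)$ is almost disjoint from its images under rational matrices of small height, apart from its obvious symmetries (Proposition 4).

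Besides the divisor bound and Minkowski's theorem, the proofs of the theorems use only the large sieve, Brun's upper bound sieve and Weil's bound for character sums. See [IK] for these.

**Notation.** We write $e(t)=e^{2\pi it}$, $\|t\|$ for the distance to $\mathbb Z$, $|\cdot|$ for the Euclidean norm and $\tau$ for the divisor function. The symbols $\mathbb E$, $\operatorname{Var}$ and $\|\cdot\|_1$ refer to $\alpha\in[0,1]$. Throughout, $N$ is large, and implied constants may depend on $f$ and $\varepsilon$.

## 2. Elementary counts

Write $D(x)=g_xd_x$, with $g_x\ge1$ and $d_x\in\mathbb Z^2$ primitive. For $G\ge1$ let
$$\mathcal X(G)=\{x\in\mathcal X:\ |d_x|\ge N^2/G\}.$$
Since $|D(x)|\le2N^2$, we have $g_x\le2G$ on $\mathcal X(G)$.

**Lemma 1.** Let $\lambda_1,\lambda_2,\lambda_3$ be nonzero integers with sum $0$ and $|\lambda_i|\le N^3$. For $1\le V\le N^3$, the form $\sum\lambda_iv_i^2$ has $O(VN^\varepsilon)$ integer zeros with $|v|\le V$.

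*Proof.* A zero satisfies
$$(\lambda_3v_3)^2-(\lambda_1v_1+\lambda_2v_2)^2=\lambda_1\lambda_2(v_1-v_2)^2.$$
If $v_1=v_2$, then $v_3=\pm v_1$. For each nonzero value of $v_1-v_2$, the divisor bound leaves $O(N^\varepsilon)$ values of $(v_3,\lambda_1v_1+\lambda_2v_2)$. These determine $v$, since $\lambda_1+\lambda_2\ne0$. ∎

**Lemma 2.** For $G\ge1$ we have $|\mathcal X\setminus\mathcal X(G)|\ll N^3G^{-1/5}$. Moreover $\sum_{x\in\mathcal X}|d_x|^{-1}\ll N^{2-1/11}$.

*Proof.* If $x\notin\mathcal X(G)$, then $|D(x)|<N^2G^{-1/5}$ or $g_x>G^{4/5}$. In the first case $0<|x_i-x_3|<NG^{-1/10}$ for $i=1,2$, which allows $O(N^3G^{-1/5})$ triples.

In the second case, note that $g_x$ divides the product of the four numbers $\gcd(x_1\pm x_3,x_2\pm x_3)$. One of them therefore exceeds $G^{1/5}$. This allows $\ll N\sum_{t>G^{1/5}}(N/t)^2\ll N^3G^{-1/5}$ triples.

For the second claim, $d_x=(d_1,d_2)$ implies $d_2x_1^2-d_1x_2^2+(d_1-d_2)x_3^2=0$. The coefficients are nonzero because the $x_i$ are distinct. By Lemma 1, the $x$ with $|d_x|\le N^{0.9}$ contribute $O(N^{1.9+\varepsilon})$. By the first claim, a dyadic range $|d_x|\asymp V\ge N^{0.9}$ contributes $\ll N^3(V/N^2)^{1/5}V^{-1}\le N^{1.88}$. ∎

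**Lemma 3.** Let $\Phi\in\mathbb Z[t]$ be a quartic with coefficients of size $N^{O(1)}$ that is not a constant times a square in $\mathbb Q[t]$. If $N^{1/4}\le T\le2N$, then $\Phi(t)$ is a square for $O(T^{1/2}\log N)$ integers $|t|\le T$.

*Proof.* Write $\Phi=\Phi_0\Phi_1^2$ in $\mathbb Z[t]$, with $\Phi_0$ nonconstant and without repeated roots. Both factors have coefficients of size $N^{O(1)}$. Hence, for all but $O(\log N)$ primes $\ell$, they keep their degrees modulo $\ell$ and $\Phi_0$ stays squarefree.

For such $\ell$, Weil's bound $\sum_{t\bmod\ell}\big(\frac{\Phi_0(t)}{\ell}\big)\ll\sqrt\ell$ shows that $\Phi(t)$ is a nonresidue on $\ell/2+O(\sqrt\ell)$ classes. There are $\gg T^{1/2}/\log N$ such primes $\ell\le T^{1/2}$, so the large sieve gives the result. ∎

## 3. Linear images of the set of differences

Call a nonsingular $2\times2$ matrix *special* if it permutes the three lines $D_1=0$, $D_2=0$ and $D_1=D_2$.

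For each permutation $\pi$ of the coordinates there is a special $\gamma_\pi\in GL_2(\mathbb Z)$ with $D(\pi x)=\gamma_\pi D(x)$. These matrices induce all six permutations of the lines, and a matrix fixing all three lines is scalar. So the special matrices are exactly the nonzero scalar multiples of the $\gamma_\pi$.

**Proposition 4.** There is an absolute constant $C_0$ with the following property. Let $s\le H$ be a positive integer. Let $A$ be a nonsingular integer matrix that is not special, with entries of absolute value at most $H$. Then
$$\#\{(x,y)\in\mathcal X^2:\ sD(y)=AD(x)\}\ll H^{C_0}N^{3-1/60}.$$

*Proof.* The count is at most $N^6$, so we may assume $H\le N^{1/100}$. Write $U\lessapprox U'$ for $U\ll H^{O(1)}N^\varepsilon U'$. We show that the count is $\lessapprox N^{2.98}$.

**Step 1: reductions.** Replacing $y$ by $sy$, we obtain
$$y_1^2-y_3^2=q_1(x),\qquad y_2^2-y_3^2=q_2(x),\tag{1}$$
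with distinct integers $y_i\in[1,HN]$. Here $q_1,q_2$ are linearly independent diagonal forms, each with integer coefficients that are $O(H^2)$ and sum to zero.

A form of this kind with a zero coefficient is a multiple of some $x_i^2-x_k^2$. Since $A$ is not special, one of $q_1,q_2,q_1-q_2$ has no zero coefficient. After permuting the $y_i$, we may assume it is $q_1$.

Since $q_1(x)=(y_1-y_3)(y_1+y_3)\neq0$, each $x$ admits $\lessapprox1$ vectors $y$. It therefore suffices to count the $x$, which we call *solutions*. For each solution fix one $y$ and put $a=y_1-y_3$. Then $a\mid q_1(x)$ and $0<|a|\le HN$.

If $|a|\le N^{0.96}$, then $|q_1(x)|\le2HN^{1.96}$. For fixed $x_2,x_3$ this leaves $\lessapprox N^{0.98}$ values of $x_1$. Also, only $O(N^{2.92})$ triples have $\gcd(x_1,x_2,x_3)>N^{0.04}$. We discard both kinds of solution.

**Step 2: a short direction.** The lattice $\mathbb Zx+a\mathbb Z^3$ has index $a^2\gcd(a,x_1,x_2,x_3)\le H^2N^{2.04}$ in $\mathbb Z^3$. By Minkowski's theorem it contains a vector $rv$, with $r\geq1$ an integer and $v$ primitive, such that
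$$r|v|\le V:=2HN^{0.68}.$$
Modulo $a$, the vector $rv$ is a multiple of $x$. Therefore
$$a\mid r^2q_1(v),\qquad x\times v\equiv0\pmod{a_0},\qquad\text{where } a_0:=\frac{|a|}{\gcd(a,r)}\ge\frac{N^{0.96}}r.\tag{2}$$

**Step 3: exceptional directions.** Suppose that $q_1(v)=0$ or that $v$ lies on a coordinate axis. Since $v$ is primitive, (2) makes $x$ a multiple of $v$ modulo $a_0$. Given $v$ and $a_0$, this leaves at most $a_0(1+N/a_0)^3\lessapprox N^3/a_0^2$ triples $x$.

Summing over $a_0\ge N^{0.96}|v|/V$ gives $\lessapprox N^{2.04}V/|v|$. By Lemma 1, the sum of $1/|v|$ over the exceptional directions is $\lessapprox1$. These directions thus account for $\lessapprox N^{2.72}$ solutions.

**Step 4: the other directions.** Now $q_1(v)\ne0$, so by (2) each pair $(r,v)$ allows $\lessapprox1$ values of $a$. Fix $r,v,a$.

The vector $(x\times v)/a_0$ lies in $\mathbb Z^3\cap v^\perp$ and has length $O(N^{0.04}r|v|)$. This planar lattice has covolume $|v|$ and contains two independent vectors of length at most $|v|$. So $x\times v$ takes $O(N^{0.08}r^2|v|)$ values, and the solutions lie on that many lines parallel to $v$.

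Take such a line through a solution $x_0$. Its solutions have the form $x_0+tv$ with $t\in\mathbb Z$ and $|t|\le T:=2N/|v|$. Note that $N^{1/4}\le T\le 2N$. Put
$$Y(t)=\frac{q_1(x_0+tv)-a^2}{2a},\qquad Z(t)=Y(t)^2+q_2(x_0+tv).$$
At a solution, (1) gives $Y=y_3$ and $Z=y_2^2$. The polynomial $Y$ has degree exactly $2$, so $Z$ is a quartic whose leading coefficient is a square.

If $Z$ is not a square in $\mathbb Q[t]$, then Lemma 3 applies to $4a^2Z$. All such lines together contribute
$$\lessapprox\sum_{0<|v|\le V}\ \sum_{r\le V/|v|}N^{0.08}r^2|v|\Big(\frac N{|v|}\Big)^{1/2}\ll N^{0.58}V^{7/2}\lessapprox N^{2.96}.$$

Suppose instead that $Z=\Psi^2$, where we choose $\Psi$ to have the same leading coefficient as $Y$. Then $(\Psi-Y)(\Psi+Y)=q_2(x_0+tv)$ has degree at most $2$, so $\Psi-Y$ is a constant $b$. Evaluating at a solution gives $b=\pm y_2-y_3$, so $b\ne0$ and $b\ne a$. On the line we have
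$$q_2=b(2Y+b)=\frac ba\,q_1+b(b-a).$$
Comparing coefficients of $t^2$ gives $b/a=\kappa:=q_2(v)/q_1(v)$. So the form $q=q_2-\kappa q_1$, which depends only on $v$, equals the nonzero constant $\kappa(\kappa-1)a^2$ on the line.

It follows that $q(v)=0$ and that the line lies in $\Pi=\{x:\nabla q(v)\cdot x=0\}$. The form $q$ is nonzero and diagonal with coefficient sum zero, so at least two of its coefficients are nonzero. At least two coordinates of $v$ are nonzero. Hence $\nabla q(v)\ne0$, and $\Pi$ is a plane.

In a basis $v,v'$ of $\Pi$ we have $q(tv+t'v')=t'^2q(v')$. So there are at most two lines of this second kind for each $(r,v,a)$. They contribute
$$\lessapprox\sum_{0<|v|\le V}\frac V{|v|}\cdot\frac N{|v|}\ll NV^2\lessapprox N^{2.36}.\qquad∎$$

From now on fix $\eta=1/(60(14+3C_0))$.

## 4. A mean value estimate

For $d=(d_1,d_2)$ put $d^\perp=(-d_2,d_1)$. For each $x$ choose $d_x^*\in\mathbb Z^2$ with $\det(d_x,d_x^*)=1$, and define $\beta_x\in\mathbb R$ by
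$$d_x^*=\beta_xd_x+\frac{d_x^\perp}{|d_x|^2}.\tag{3}$$

**Lemma 5.** Let $1\le G,P\le N^\eta$, let $g\geq1$, and put
$$S(m)=\sum_{\substack{x\in\mathcal X(G)\\ g_x=g}}\ \sum_{1\le p\le P}a_{x,p}\,e(-mp\beta_x),\qquad a_{x,p}\ll1,$$
where $p$ runs over integers. For integers $1\le r\le N^\eta$ and real $Q\ge N^{4-2\eta}$,
$$\sum_{|m|\le Q}|S(rm)|^2\ll QN^3P.$$

*Proof.* Majorise the range of $m$ by a Fejér kernel and apply Poisson summation. The sum is then $O(Q)$ times the number of quadruples $(x,y,p,p')$ with
$$\|rp\beta_x-rp'\beta_y\|\le N^{-4+2\eta}.$$
We must show that there are $O(N^3P)$ such quadruples.

Given one, put $s=rp$ and $s'=rp'$. Write $s\beta_x-s'\beta_y=h+\vartheta$, with $h\in\mathbb Z$ and $|\vartheta|\le N^{-4+2\eta}$. Define a matrix $A$ by
$$Ad_x=sd_y,\qquad Ad_x^*=s'd_y^*+hd_y.$$
It is integral and has determinant $ss'$. Since $g_x=g_y$, we have $AD(x)=sD(y)$. By (3),
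$$A\,\frac{d_x^\perp}{|d_x|^2}=-\vartheta d_y+s'\frac{d_y^\perp}{|d_y|^2}.$$
Now $s,s'\le N^{2\eta}$ and $N^{2-\eta}\le|d_x|,|d_y|\le2N^2$. So $A$ maps the orthogonal unit vectors $d_x/|d_x|$ and $d_x^\perp/|d_x|$ to vectors of length $O(N^{3\eta})$. Its entries are therefore $O(N^{3\eta})$.

There are thus $O(N^{14\eta})$ choices of $(p,p',A)$. By Proposition 4, those with $A$ not special give $O(N^{(14+3C_0)\eta+3-1/60})=O(N^3)$ quadruples.

If $A$ is special, then $A=\pm s\gamma_\pi$, because $d_x$ and $d_y$ are primitive. Taking determinants gives $p=p'$. Also $D(y)=\pm D(\pi x)$, so the three numbers $y_i^2\mp(\pi x)_i^2$ have a common value $k$, with $|k|\le2N^2$. If $k=0$, then $y=\pi x$. Each $k\ne0$ has $O(N^\varepsilon)$ representations as a sum or difference of two squares. So there are $O(N^3+N^{2+\varepsilon})$ pairs $(x,y)$ for each $p$. ∎

## 5. Sorting triples by a determinant

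Fix $f\in C_c^\infty(\mathbb R^2)$, supported in the disc of radius $C\ge1$ about the origin, and let $1\le L\le N$. For $\mathcal Y\subset\mathcal X$ and a bounded $w:\mathbb Z\to\mathbb R$, define
$$R[\mathcal Y,w](\alpha)=\frac1{NL^2}\sum_{x\in\mathcal Y}\sum_{u\in\mathbb Z^2}w\big(\det(d_x,u)\big)\,f\Big(\frac NL(\alpha D(x)-u)\Big).$$
Thus $R_{N,L}=R[\mathcal X,1]$. Put
$$J_x=\frac{L|d_x|}N,\qquad M_x=\frac{N|d_x|}L,\qquad f_x(s,t)=f\Big(\frac{sd_x-td_x^\perp}{|d_x|}\Big),$$
and let $F_x(\xi,t)=\int f_x(s,t)e(-\xi s)\,ds$. The $F_x$ form a bounded family of Schwartz functions, and they vanish for $|t|>C$.

Write $u=hd_x+jd_x^*$, so that $j=\det(d_x,u)$. By (3),
$$f\Big(\frac NL(\alpha D(x)-u)\Big)=f_x\big(M_x(g_x\alpha-j\beta_x-h),\ j/J_x\big).\tag{4}$$
Since $NL^2M_x=N^3J_x$, Poisson summation in $h$ gives
$$R[\mathcal Y,w](\alpha)=\frac1{N^3}\sum_{x\in\mathcal Y}\frac1{J_x}\sum_{j,n\in\mathbb Z}w(j)\,F_x\Big(\frac n{M_x},\frac j{J_x}\Big)\,e(ng_x\alpha-nj\beta_x).\tag{5}$$
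Integrating the absolute value of (4) instead gives
$$\|R[\mathcal Y,w]\|_1\ll\frac1{N^3}\sum_{x\in\mathcal Y}\frac1{J_x}\sum_{|j|\le CJ_x}|w(j)|.\tag{6}$$

By Lemma 2, $N^{-3}\sum_xJ_x^{-1}\ll N^{-1/11}$. Also $J_x^{-1}\sum_jF_x(0,j/J_x)=\int f+O(J_x^{-1})$. Hence
$$\|R[\mathcal Y,1]\|_1\ll\frac{|\mathcal Y|}{N^3}+N^{-1/11},\qquad \mathbb E\,R[\mathcal Y,1]=\frac{|\mathcal Y|}{N^3}\int f+O(N^{-1/11}).\tag{7}$$

The next proposition is the main estimate. Its essential feature is the factor $1/P$.

**Proposition 6.** Let $1\le G,P\le N^\eta$, let $\mathcal Y\subset\mathcal X(G)$, and put $K=LN/P$. Let $\mathcal P\subset\mathbb Z\cap(P/2,P]$ and $\mathcal K\subset\mathbb Z\setminus\{0\}$, and let
$$w(j)=\sum_{\substack{p\in\mathcal P,\ k\in\mathcal K\\ pk=j}}b_k,\qquad|b_k|\le1.$$
Suppose that $\mathcal K'=\mathcal K\cap[-4CK,4CK]$ has $O(\delta K)$ elements. Suppose also that
$$\#\{k\in\mathcal K:\ k\mid m\}\ll\sum_{r\mid m,\ 1\le r\le N^\eta}\lambda(r)\qquad(0<|m|\le N^{10}),\tag{8}$$
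where $\lambda\ge0$ and $\lambda(1)=1$. Then, with $\Lambda=\sum_{r\le N^\eta}\lambda(r)/r$,
$$\operatorname{Var}R[\mathcal Y,w]\ll\frac{G^{10}\delta\Lambda}{PL}.$$

*Proof.* There are at most $2G$ values of $g_x$. By the triangle inequality in $L^2$, it suffices to prove the bound with $G^8$ in place of $G^{10}$ when $g_x=g$ is constant on $\mathcal Y$.

Put $J=LN$, $M=N^3/L$ and $\nu_x=N^2/|d_x|\in[\frac12,G]$, and let
$$W_{x,p}(\xi,t)=\nu_xF_x(\nu_x\xi,\ \nu_xpt/P).$$
This vanishes for $|t|>4C$. By (5), the variance is $\sum_{n\ne0}|c(n)|^2$, where
$$c(n)=\frac1{N^3J}\sum_{k\in\mathcal K'}b_k\sum_{x\in\mathcal Y}\sum_{p\in\mathcal P}W_{x,p}\Big(\frac nM,\frac kK\Big)e(-nkp\beta_x).$$

We first separate the variables. The derivatives of $(1+\xi^2)W_{x,p}$ of order at most $3$ have $L^1(\mathbb R^2)$ norm $O(G^4)$. Fourier inversion therefore gives
$$W_{x,p}(\xi,t)=\frac{G^4}{1+\xi^2}\int_{\mathbb R^2}a_{x,p}(\theta)\,\frac{e(\theta_1\xi+\theta_2t)}{(1+|\theta|)^3}\,d\theta,\qquad a_{x,p}(\theta)\ll1.$$
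Put $S_\theta(m)=\sum_{x,p}a_{x,p}(\theta)e(-mp\beta_x)$. The Cauchy–Schwarz inequality in $\theta$ and $k$ gives
$$\sum_{n\ne0}|c(n)|^2\ll\frac{G^8\delta K}{N^6J^2}\,\sup_\theta\sum_{n\ne0}\sum_{k\in\mathcal K'}\frac{|S_\theta(nk)|^2}{(1+|n|/M)^4}.$$

Now set $m=nk$ and $X=KM=N^4/P$. Since $|n|/M\gg|m|/X$, the double sum is
$$\ll\sum_{m\ne0}\#\{k\in\mathcal K':\ k\mid m\}\,\frac{|S_\theta(m)|^2}{(1+|m|/X)^4}.$$
The terms with $|m|>N^{10}$ contribute $O(1)$, by the trivial bounds $|\mathcal K'|\ll N^2$ and $|S_\theta|^2\ll N^7$.

For the other terms we use (8) and write $m=rm'$. As $X/r\ge N^{4-2\eta}$, Lemma 5 bounds their contribution by
$$\ll\sum_{r\le N^\eta}\lambda(r)\sum_{i\ge0}2^{-4i}\sum_{|m'|\le2^iX/r}|S_\theta(rm')|^2\ll\Lambda XN^3P=\Lambda N^7.$$
The variance is therefore $\ll G^8\delta\Lambda KN/J^2=G^8\delta\Lambda/(PL)$. ∎

## 6. Proof of Theorems 1 and 3

Let $2\le z\le N^\eta$ and put $\rho=\log z/\log N$. Let $I$ be the set of primes in $(z,N^\eta]$, and let $\omega(k)$ be the number of primes of $I$ dividing $k$. Define $w_1(0)=0$ and
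$$w_1(j)=\sum_{p\in I,\ p\mid j}\frac1{1+\omega(j/p)}\qquad(j\ne0).$$
Since $\omega(j/p)\ge\omega(j)-1$, we have $0\le w_1\le1$. Moreover $w_1(j)=1$ unless $j=0$, or $\omega(j)=0$, or $p^2\mid j$ for some $p\in I$.

Let $G\le N^\eta$ and $\mathcal Y'\subset\mathcal X(G)$, so that $J_x\ge N^{1-\eta}$ on $\mathcal Y'$. Brun's sieve gives
$$\#\{0<|j|\le T:\ \omega(j)=0\}\ll\rho T\qquad(T\ge N^{1-\eta}).\tag{9}$$
The other exceptional $j$ with $|j|\le T$ number $O(T/z)$. So (6) gives
$$\|R[\mathcal Y',1-w_1]\|_1\ll\frac{|\mathcal Y'|}{N^3}\Big(\rho+\frac1z\Big).\tag{10}$$

To treat $w_1$ we use an inequality of the type due to Landreau [La]. For some constant $t$,
$$\tau(|m|)\ll\sum_{r\mid m,\ 1\le r\le N^\eta}\tau(r)^t\qquad(0<|m|\le N^{10}).$$
To see this, remove the $O(1)$ prime factors of $m$ that exceed $N^{\eta/2}$. Group the rest greedily into at most $t=O(1)$ factors, each at most $N^\eta$. Then use $\tau(ab)\le\tau(a)\tau(b)$ and take the factor with the most divisors.

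Thus (8) holds for $\mathcal K=\mathbb Z\setminus\{0\}$, with $\Lambda\ll(\log N)^{C_1}$ for an absolute constant $C_1$. Split $I$ into the ranges $(P/2,P]$ with $P=2^{-i}N^\eta>z$. Apply Proposition 6 to each range, with $b_k=1/(1+\omega(k))$ and $\delta=1$. Summing the standard deviations gives
$$\operatorname{Var}R[\mathcal Y',w_1]\ll G^{10}(\log N)^{C_1}/z.\tag{11}$$

Put $B=C_1+210$.

**Proposition 7.** Let $\mathcal Y\subset\mathcal X$ have $\sigma N^3>0$ elements, and put $U=\sigma^{-1}\log N$. If $U^B\le N^\eta$, then
$$\Big\|\sigma^{-1}R[\mathcal Y,1]-\int f\Big\|_1\ll\frac{\log U}{\log N}.$$

*Proof.* Take $G=U^{20}$, $z=U^B$ and $\mathcal Y'=\mathcal Y\cap\mathcal X(G)$. Write $R[\mathcal Y,1]=R[\mathcal Y',w_1]+E$. The hypothesis gives $N^{-1/11}\le U^{-1}\ll\sigma\rho$. By Lemma 2, (7) and (10),
$$\|E\|_1\ll U^{-4}+N^{-1/11}+\sigma(\rho+1/z)\ll\sigma\rho.$$
By (7) again, $\mathbb E\,R[\mathcal Y',w_1]=\sigma\int f+O(\sigma\rho)$. By (11), the standard deviation of $R[\mathcal Y',w_1]$ is $O(U^{-5})=O(\sigma\rho)$. The result follows. ∎

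Taking $\mathcal Y=\mathcal X$ proves the estimate in Theorem 1. Convergence for general test functions follows by approximating from above and below.

For Theorem 3, take $N=a_n$ and $L=N/n$, and let $\mathcal Y$ consist of the triples drawn from $\{a_1,\dots,a_n\}$. The triple correlation in question is $(N/n)^3R[\mathcal Y,1]$. Since $\sigma\sim(n/N)^3=N^{-o(1)}$, Proposition 7 applies and its bound tends to zero. ∎

## 7. Proof of Theorem 2 and the Corollary

It suffices to treat $f\ge0$. Fix a countable family $\mathcal F=\{f_1,f_2,\dots\}$ of nonnegative functions in $C_c^\infty(\mathbb R^2)$ with the following property. For each test function $f\ge0$ and each $\varepsilon>0$, there are $f^\pm\in\mathcal F$ such that
$$\int(f^+-f^-)<\varepsilon,\qquad f^-(v)\le f(tv)\le f^+(v)\tag{12}$$
for all $v$ and all $t$ sufficiently close to $1$. Nonnegative rational combinations of smoothed indicators of rational rectangles provide such a family.

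### Part (a)

By Theorem 1 there are constants $c_i>0$ such that
$$\Delta_N(\alpha)=\sum_ic_i\Big|R_{N,1}(f_i,\alpha)-\int f_i\Big|$$
satisfies $\mathbb E\Delta_N\le\log\log N/\log N$ for $N\ge16$. The series
$$\sum_{N\ge16}\frac{\Delta_N(\alpha)}{N(\log\log N)^{5/2}}$$
then has finite expectation, so it converges for almost every $\alpha$. For such $\alpha$, the set $\mathcal E_\alpha=\{N\geq16:\ \Delta_N(\alpha)>(\log\log N)^{-1/2}\}$ satisfies the stated bound. Outside it we have convergence for every $f_i$, and hence for every test function by (12).

### Two tail bounds

Let $f\in\mathcal F$. Take
$$z=(\log N)^B,\qquad G_1=(\log N)^{20},\qquad G_2=\min(L^{1/11},G_1),$$
so that $\rho\asymp\log\log N/\log N$. Put $R_1=R[\mathcal X(G_1),w_1]$. By Section 6,
$$\mathbb ER_1=\int f+O(\rho),\qquad\operatorname{Var}R_1\ll(\log N)^{-10}.$$
Since $R_{N,L}\ge R_1$, Chebyshev's inequality gives, for fixed $\varepsilon>0$,
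$$\operatorname{meas}\Big\{\alpha:\ R_{N,L}(f,\alpha)<\int f-\varepsilon\Big\}\ll(\log N)^{-10}.\tag{13}$$

For a two-sided bound we must also treat the $j$ with $\omega(j)=0$. Call a positive integer *smooth* if all its prime factors are at most $z$. Let $\mathcal K$ be the set of integers $\pm st$, where $s\le N^\eta$ is smooth and all prime factors of $t\ge1$ exceed $N^\eta$. Put
$$w_2=1_{\mathcal K},\qquad w_3=1-w_1-w_2,\qquad R_2=R[\mathcal X(G_2),w_2].$$

Apply Proposition 6 to $R_2$, with $P=1$ and $\mathcal P=\{1\}$. By (9) we may take $\delta=\rho$. An integer $0<|m|\le N^{10}$ has $O(1)$ divisors $t$ of the above kind. So (8) holds with $\lambda$ the indicator of the smooth numbers, and $\Lambda\ll\log z$. Together with (6) and (9), this gives
$$\mathbb ER_2\ll\rho,\qquad\operatorname{Var}R_2\ll\frac{G_2^{10}\rho\log z}L\le\frac{\rho\log z}{L^{1/11}}.$$

Next, $0\le w_3\le1$. We have $w_3(j)=0$ unless $j=0$, or $p^2\mid j$ for some $p\in I$, or $j$ has a smooth divisor exceeding $N^\eta$. By Rankin's trick,
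$$\sum_{\substack{s>N^\eta\\ s\text{ smooth}}}\frac1s\le N^{-\eta/\log z}\prod_{p\le z}\big(1-p^{-1+1/\log z}\big)^{-1}\ll N^{-\eta/\log z}(\log z)^{O(1)}\ll\frac1z.$$
Hence $\sum_{|j|\le T}w_3(j)\ll T/z$ for $T\ge N^{1-\eta}$. Now
$$R_{N,L}-R_1-R_2=R[\mathcal X(G_1)\setminus\mathcal X(G_2),w_2]+R[\mathcal X(G_1),w_3]+R[\mathcal X\setminus\mathcal X(G_1),1].$$
By Lemma 2, (6), (7) and (9), the $L^1$ norm of this is $O(\rho G_2^{-1/5}+(\log N)^{-4})$. The inequalities of Markov and Chebyshev therefore give
$$\operatorname{meas}\Big\{\alpha:\ \Big|R_{N,L}(f,\alpha)-\int f\Big|>\varepsilon\Big\}\ll\frac{(\log\log N)^2}{L^{1/55}\log N}+\frac1{(\log N)^4}.\tag{14}$$

### Parts (b) and (c)

Fix a rational $\theta>1$ and put $N_k=\lceil\theta^k\rceil$. Take $N=N_k$ in (14), and sum over the $O(k)$ powers $L$ of $\theta$ with $(\log\log N_k)^{199}\le L\le N_k$. The total is
$$\ll_\theta k^{-1}(\log k)^{2-199/55}+k^{-3}.$$
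This is summable in $k$, because $199/55>3$. By the Borel–Cantelli lemma, for almost every $\alpha$ we have $R_{N_k,L}(f,\alpha)\to\int f$, uniformly over these $L$. This holds simultaneously for all $f\in\mathcal F$ and all rational $\theta>1$.

Now let $f\ge0$ be any test function. Choose $f^\pm$ as in (12), and take $\theta$ close to $1$. Suppose that $N_k\le N<N_{k+1}$ and $(\log\log N)^{200}\le L\le N$. Let $L'$ be the power of $\theta$ with $\theta^2\le L/L'<\theta^3$. For large $k$, $L'$ lies in the above range for both $N_k$ and $N_{k+1}$, and (12) gives
$$N_kL'^2R_{N_k,L'}(f^-,\alpha)\le NL^2R_{N,L}(f,\alpha)\le N_{k+1}L'^2R_{N_{k+1},L'}(f^+,\alpha).$$
Letting $N\to\infty$, then $\theta\to1$, then $\varepsilon\to0$ proves (c).

The bound (13) is summable along $N_k$. The same argument with $L=L'=1$, using only the left inequality, gives $\liminf_N R_{N,1}(f,\alpha)\ge\int f$. Part (a) gives the reverse inequality. This proves (b). ∎

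### Proof of the Corollary

For (i), the third factorial moment equals $R_{N,1}(f,\alpha)$ with
$$f(v)=\int_0^s1_{[0,s]}(t+v_1)\,1_{[0,s]}(t+v_2)\,dt,\qquad\int f=s^3.$$
The second factorial moment tends to $s^2$ by the pair correlation theorem [RS, Theorem 1]. The mean is $s$. Theorem 2(a) now gives (i).

For (ii), let $\nu(n)$ be the number of other points in the arc $[\alpha n^2,\alpha n^2+s/N]$. Then $\nu-\binom\nu2\le1_{\nu\ge1}\le\nu$. The average of $\nu$ over $n\le N$ tends to $s$ by [RS, Theorem 1]. The average of $\binom\nu2$ is $\frac12R_{N,1}(1_{[0,s]^2},\alpha)$, which tends to $s^2/2$ by Theorem 2(a). ∎
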